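\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\title[Periodic optimization of analytic potentials]{Typical periodic optimization of real analytic potentials over expanding maps in any dimension}
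\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over every expanding map, in any dimension, a typical real analytic potential has a unique maximizing measure, and that this measure is supported on a periodic orbit. This holds in the topological and in the probabilistic sense, so the conjectures of Yuan--Hunt and of Hunt--Ott (in its prevalence form) are true for expanding maps in the real analytic category. In fact, adding one explicit random entire function to an arbitrary Lipschitz potential gives a stably periodic maximizing measure almost surely. The map need not be analytic, conformal or generic.
\end{abstract}

\maketitle

\section{Introduction}

Let $T:M\to M$ be a continuous map of a compact metric space, and write $\mu(f)=\int f\,d\mu$. For a continuous potential $f:M\to\R$, put
\[
\beta(f)=\max\{\mu(f):\ \mu\text{ is a $T$-invariant Borel probability measure}\}.
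\]
The measures attaining this maximum are called \emph{maximizing}, and describing them is the subject of \emph{ergodic optimization}. Its central problem is \emph{typically periodic optimization} (TPO): for a chaotic map and a typical regular potential, the maximizing measure should be carried by a periodic orbit. Hunt and Ott \cite{HO96} conjectured this in a probabilistic sense. Yuan and Hunt \cite{YH99} conjectured it in a topological sense, for expanding maps and Axiom~A diffeomorphisms.

For potentials of low regularity much is known. Following \cite{YH99,BQ07,Mor08}, Contreras \cite{Con16} proved the topological conjecture for Lipschitz potentials over expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} extended this to $C^1$ potentials and to hyperbolic systems. After \cite{BZ16,DLZ24}, Hao, Koval and Li \cite{HKL26} recently proved prevalence for Lipschitz potentials over subshifts of finite type. These proofs modify the potential at small scales, which cannot be done in the analytic category.

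The known results for analytic potentials rely on the order structure of the circle. Bousch \cite{Bou00} treated trigonometric polynomials of degree one over the doubling map. Gao and Shen \cite{GS} proved that over an analytic expanding circle map, the maximizing measures of an analytic potential have zero entropy, unless the potential is cohomologous to a constant. (See \cite{BHLS} for an analogue concerning Lyapunov exponents of rational maps.) Using this, Gao, Shen and Zhang \cite{GSZ} proved TPO for analytic and $C^r$ potentials over analytic expanding circle maps, and for $C^r$ potentials over generic $C^r$ expanding circle maps. The surveys \cite{Boc18,Jen19} give more background.

In this paper we prove TPO for analytic potentials over all expanding maps. Let $M\subset\R^D$ be compact. We call $T:M\to M$ \emph{expanding} if it is Lipschitz and open, and if there are $\lambda>1$ and a metric $d$, bi-Lipschitz equivalent to the Euclidean one, such that
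\begin{equation}\label{eq:exp}
d(Tx,Ty)\ge\lambda\, d(x,y)
\end{equation}
for all sufficiently close $x,y$. Examples are $C^1$ expanding maps of closed manifolds and hyperbolic rational maps on their Julia sets. A function $f\in\Lip(M)$ is \emph{locked} if the invariant measure on some periodic orbit is the unique maximizing measure of every function in a neighborhood of $f$ in $\Lip(M)$.

For a multi-index $\alpha\in\mathbb{Z}_{\ge0}^D$ let $e_\alpha(x)=x^\alpha$. Consider the entire function
\[
\varphi_\bt=\sum_\alpha \frac{t_\alpha}{\alpha!}\,e_\alpha,\qquad \bt=(t_\alpha),\quad t_\alpha\in[-1,1].
\]
Let $\PP$ be the measure under which the $t_\alpha$ are independent and uniformly distributed.

\begin{maintheorem}
Let $T$ be an expanding map of a compact set $M\subset\R^D$, and let $f:M\to\R$ be Lipschitz. Then $f+\varphi_\bt$ is locked for $\PP$-almost every $\bt$.
\end{maintheorem}

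The first ingredient of the proof is a transversality result about the places where backward orbits in the support of the maximizing measure separate. After rescaling $d$, we assume that \eqref{eq:exp} holds whenever $d(x,y)\le1$, and that the inverse branches of $T$ are defined on closed balls of radius $1$; see \cite[\S4.1]{PU10}. Fix a Lipschitz constant $\Lambda\ge\max(\lambda,3)$ of $T$. For $Y\subset M$, let $p_Y(n)$ be the least number of sets of diameter at most $\Lambda^{-n}$ that cover $Y$.

\begin{defn}
A \emph{past} in $Y$ is a sequence $\bx=(x_i)_{i\ge0}$ in $Y$ with $Tx_{i+1}=x_i$. For $0<\eta\le1$, an \emph{$\eta$-fork} is a pair of pasts $(\bx,\bx')$ with
\[
d(x_0,x_0')\le\eta,\qquad d(x_1,x_1')>1.
\]
The set $Y$ has \emph{property $P(k,n)$} if, for all $\eta\in[\Lambda^{-n},1]$ and all $\eta$-forks $(\bx,\bx')$, $(\by,\by')$ in $Y$,
\[
\max\{d(x_k,y_k),d(x_k',y_k')\}\le\Lambda^{-2k}\quad\Longrightarrow\quad d(x_0,y_0)\le\lambda^{k/2}\eta .
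\]
\end{defn}

Thus $k$ steps of its two pasts locate a fork almost as precisely as it is defined.

\begin{thm}[Transversality]\label{thm:trans}
For $\PP$-almost every $\bt$, the function $f+\varphi_\bt$ has a unique maximizing measure, and its support $X$ is either finite or has the following properties. There are a constant $C$ and integers $k(n)\to\infty$ such that for all large $n$,
\[
k(n)\le(\log n)^4,\qquad X\text{ has property }P(k(n),n),\qquad p_X(n)\le n(\log n)^C.
\]
\end{thm}

A failure of $P(k,n)$ imposes an approximate linear equation on $\bt$, so the task is to count the equations that can occur. As in \cite{GSZ}, which adapts an argument of Tsujii \cite{Tsu01}, we begin with zero entropy. In higher dimension this is not enough, because the equation depends on the direction between two nearby points, and hence on a long piece of orbit. We control the number of equations by Gusfield's method for parametric shortest paths \cite{Gus80}. Lower complexity then gives better transversality, which in turn lowers the complexity.

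The Main Theorem is deduced as follows. Suppose that $X$ is infinite. At almost every parameter the convex function $\beta$ has a quadratic upper bound. This forces all closed pseudo-orbits in $X$ to give nearly the same averages to polynomials. Since $X$ is so thin, it follows that locally constant functions on $X$ are cohomologous to constants, with explicit bounds. Next we classify forks by $k$ steps of their pasts, and find a long range of scales in which no class disappears. In this range the length of the shortest closed pseudo-orbit grows too fast to be compatible with the bound on $p_X$. The last step cuts pseudo-orbits in two, an idea from \cite{HLMXZ}. The principle that competitive orbits must have equal frequencies is used for symbolic systems in \cite{HKL26}.

We now state some consequences. Recall from \cite{HSY92} that a Borel subset $S$ of a Fr\'echet space is \emph{prevalent} if some compactly supported probability measure gives full mass to every translate of $S$. Let $M$ be a closed real analytic manifold, embedded analytically in $\R^D$, and let $\Omega$ be a bounded neighborhood of $M$ in its complexification in $\mathbb{C}^D$. Denote by $H^\infty(\Omega)$ the Banach space of bounded holomorphic functions on $\Omega$ that are real on $M$. The space $C^\omega(M)$ is the inductive limit of these spaces.

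\begin{thm}\label{thm:analytic}
Let $T$ be a $C^1$ expanding map of a closed real analytic manifold $M$. The locked functions form an open, dense and prevalent subset of each $H^\infty(\Omega)$, and an open and dense subset of $C^\omega(M)$.
\end{thm}

For analytic maps of the circle this follows from \cite[Theorem C]{GSZ}. Since $f$ is arbitrary in the Main Theorem, the same perturbation works in the smooth classes, with no genericity assumption on $T$.

\begin{thm}\label{thm:Cr}
Let $T$ be a $C^1$ expanding map of a closed smooth manifold $M$, and let $r\in\{1,2,\dots,\infty\}$. The locked functions form an open, dense and prevalent subset of $C^r(M)$.
\end{thm}

Hunt and Ott originally considered families with finitely many parameters.

\begin{thm}\label{thm:family}
Let $T$ be as in the Main Theorem, and let $s\mapsto f_s$ be a continuous map from $[0,1]^N$ to $\Lip(M)$. For $\PP$-almost every $\bt$, the set of $s$ such that $f_s+\varphi_\bt$ is locked is open and has full Lebesgue measure in $[0,1]^N$.
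\end{thm}

We do not treat Axiom~A diffeomorphisms. The paper is organized as follows. Theorem~\ref{thm:trans} is proved in \S\ref{sec:trans}, the Main Theorem in \S\ref{sec:main}, and Theorems~\ref{thm:analytic}--\ref{thm:family} in \S\ref{sec:cor}.

\section{A transversality result}\label{sec:trans}

In this section we prove Theorem~\ref{thm:trans}. The letters $C,c$ denote positive constants which may change from line to line and never depend on the scale.

Fix an integer $\kappa$ with $\lambda^\kappa\ge\Lambda$. If $d(T^ix,T^iy)\le1$ for $0\le i\le n$, then $d(x,y)\le\lambda^{-n}$. Recording the positions of an orbit at times $0,n,\dots,(\kappa m-1)n$, we obtain
\begin{equation}\label{eq:submult}
p_Y(mn)\le p_Y(n)^{\kappa m}\qquad\text{if }TY\subset Y\text{ and }m,n\ge1.
\end{equation}

\subsection{Sub-actions and convexity}

We use two standard facts. The first is shadowing: for small $\delta$, every closed $\delta$-pseudo-orbit is $C\delta$-shadowed by a periodic orbit \cite[\S4.2]{PU10}. The second is Ma\~n\'e's lemma (see \cite{Bou11,Con16}): for each Lipschitz $F$ there is a \emph{sub-action} $u$ such that
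\begin{equation}\label{eq:mane}
\begin{gathered}
E_F:=u\circ T-u-F+\beta(F)\ge0,\\
|u(x)-u(y)|\le C\Lip(F)\,d(x,y)\quad\text{if }d(x,y)\le1.
\end{gathered}
\end{equation}
No transitivity is needed here. With $S_n$ denoting Birkhoff sums, one can take $u(x)=\sup\{S_n(F-\beta(F))(y):n\ge0,\ T^ny=x\}$. This is finite because every orbit segment splits into boundedly many single steps and almost closed segments.

An invariant measure is maximizing if and only if $E_F$ vanishes on its support. Hence, if the maximizing measure is unique, its support is uniquely ergodic and minimal.

Call $\bt$ \emph{regular} if there is $K$ such that $F=f+\varphi_\bt$ satisfies
\begin{equation}\label{eq:reg}
\beta(F+se_\alpha)+\beta(F-se_\alpha)-2\beta(F)\le K^{|\alpha|+1}\alpha!\,s^2\qquad\text{for all }\alpha\text{ and all }s\in\R.
\end{equation}
The next lemma is a second order version of prevalent uniqueness \cite{Mor21}.

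\begin{lem}\label{lem:reg}
Almost every $\bt$ is regular. If $\bt$ is regular, then $F$ has a unique maximizing measure $\mu$, and every invariant probability measure $\nu$ satisfies
\begin{equation}\label{eq:QG}
|\nu(e_\alpha)-\mu(e_\alpha)|^2\le4K^{|\alpha|+1}\alpha!\,\big(\beta(F)-\nu(F)\big)\qquad\text{for all }\alpha.
\end{equation}
\end{lem}

\begin{proof}
Suppose $M\subset[-r,r]^D$. Fix all coordinates except $t_\alpha$, and regard $\beta(F)$ as a function $b$ of $t_\alpha/\alpha!\in\R$. It is convex and $r^{|\alpha|}$-Lipschitz, so $b''$ is a measure of mass at most $2r^{|\alpha|}$. The left side of \eqref{eq:reg} is at most $2s^2$ times the Hardy--Littlewood maximal function of $b''$ at $t_\alpha/\alpha!$. By the weak type inequality, this maximal function exceeds $L(2r)^{|\alpha|}\alpha!$ with probability at most $3\cdot2^{-|\alpha|}/L$. Summing over $\alpha$ and letting $L\to\infty$ proves the first claim.

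If $\mu$ is any maximizing measure, the left side of \eqref{eq:reg} is at least
\[
s\big(\nu(e_\alpha)-\mu(e_\alpha)\big)-\big(\beta(F)-\nu(F)\big).
\]
Optimizing in $s$ gives \eqref{eq:QG}. Uniqueness follows since polynomials are dense in $C(M)$.
\end{proof}

For regular $\bt$, we denote the support of the maximizing measure by $X_\bt$.

\subsection{Rectangles}

Two $\eta$-forks $(\bx,\bx')$ and $(\by,\by')$ form a \emph{rectangle of depth $k\ge1$ and width} $w=d(x_0,y_0)$ if $w\ge\eta$ and
\[
d(x_i,y_i)\le1,\qquad d(x_i',y_i')\le1\qquad(0\le i\le k).
\]
Both distances are then at most $3\lambda^{-i}w$. We associate to the rectangle the functional
\[
R(g)=\sum_{i=1}^k\big[g(x_i)-g(y_i)-g(x_i')+g(y_i')\big],
\]
so that $|R(g)|\le Cw\Lip(g)$. Put $\|R\|_q=\max_{|\alpha|\le q}|R(e_\alpha)|$. The following is an approximate form of the comparison of pasts in \cite[Lemma 3.5]{GS}.

\begin{lem}\label{lem:upper}
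If $E_F\le\delta$ at the $4k$ points occurring in $R$, then
\[
|R(F)|\le C\Lip(F)(\eta+\lambda^{-k}w)+2k\delta .
\]
\end{lem}

\begin{proof}
By telescoping, $R(F)+R(E_F)$ equals
\[
[u(x_0)-u(x_0')]-[u(y_0)-u(y_0')]-[u(x_k)-u(y_k)]+[u(x_k')-u(y_k')].
\]
Now apply \eqref{eq:mane}.
\end{proof}

\begin{lem}\label{lem:lower}
There is an integer $\pi_0=\pi_0(T)$ with the following property. If a compact set $U\subset M$ contains no periodic point of period at most $\pi_0$, then there are $q$, $c>0$ and $w_0\in(0,1]$ such that
\[
\|R\|_q\ge cw
\]
for every rectangle with $x_0\in U$ and $w\le w_0$.
\end{lem}

\begin{proof}
Let $\chi$ be a smooth function on $\R^D$ which equals $1$ on the unit ball and vanishes outside the ball of radius $2$. For $\theta>0$ put
\[
g(z)=\langle v,z-x_1\rangle\,\chi\Big(\frac{z-x_1}{\theta}\Big),\qquad v=\frac{x_1-y_1}{|x_1-y_1|}.
\]
Then $\Lip(g)$ is bounded independently of $\theta$. If $w$ is small compared with $\theta$, then $g(x_1)-g(y_1)=|x_1-y_1|\ge c_0w$, where $c_0=c_0(T)$. Choose $\pi_0$ so that the terms with $i>\pi_0$ contribute at most $c_0w/2$ to $|R(g)|$.

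All remaining terms vanish if $\theta$ and $w_0$ are small in terms of $U$. This is clear for $x_1'$ and $y_1'$. Suppose that a point $z$ with index $2\le i\le\pi_0$ satisfies $|z-x_1|\le2\theta$. Then $T^iz$ lies within $2w$ of $x_0$ and within $C\Lambda^{\pi_0}\theta$ of $T^{i-1}x_0$. This is impossible, since $d(T^{i-1}x,x)$ is bounded below on $U$. Hence $|R(g)|\ge c_0w/2$.

With $\theta$ fixed, the functions $g$ lie in a compact subset of $C^1(\mathbb B)$, where $\mathbb B$ is a closed ball containing $M$. So finitely many polynomials approximate all of them to any prescribed $C^1$ accuracy. With sufficient accuracy, one of these polynomials $Q$ satisfies $|R(Q)|\ge c_0w/4$, and the lemma follows.
\end{proof}

\subsection{Zero entropy}

\begin{prop}\label{prop:entropy}
If $\bt$ is regular, then $p_{X_\bt}(n)=e^{o(n)}$.
\end{prop}

\begin{proof}
By unique ergodicity and the variational principle, it suffices to show that the entropy $h$ of the maximizing measure $\mu$ is zero. Suppose $h>0$. Then $X_\bt$ has no periodic point, and we apply Lemma~\ref{lem:lower} with $U=X_\bt$.

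Partition $M$ by a cubical grid into cells of diameter at most $w_0/\Lambda$. This partition is a generator. By Fubini's theorem, we may translate the grid so that the $r$-neighborhood of its walls has $\mu$-measure $O(r^{1/2})$. Fix $\eps\in(0,1/2)$ with $\Lambda^{2\eps}<\lambda^{1/4}$. For large $n$ put
\[
m=\lfloor\eps n\rfloor,\qquad \delta=h\eps/30,\qquad s=\lambda^{-n/4}.
\]
By \eqref{eq:reg}, for $|\alpha|\le q$ we have
\[
\mu(E_{F+se_\alpha})=\beta(F+se_\alpha)-\beta(F)-s\mu(e_\alpha)\le Cs^2 .
\]
Call a full orbit $(z_i)_{i\in\mathbb Z}$ in $X_\bt$, with $z_{i+1}=Tz_i$, \emph{good} if:
\begin{itemize}
\item its itinerary on each of the intervals $J=[-n,-m)$, $[-m,0)$, $[0,m)$, $[m,n)$ has probability at least $e^{-h|J|-\delta n}$;
\item its itinerary on $[-n,n)$ has probability at most $e^{-2hn+\delta n}$;
\item for $|i|\le n$, the point $z_i$ is at distance at least $n^{-3}$ from the walls, and $E_{F+se_\alpha}(z_i)\le n^2s^2$ for all $|\alpha|\le q$.
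\end{itemize}
By the Shannon--McMillan theorem and Markov's inequality, good orbits have measure at least $1/2$ in the natural extension.

Form a bipartite graph by joining, for each good orbit, its itinerary $a$ on $[-n,0)$ to its itinerary $b$ on $[0,n)$. Each side has at most $e^{hn+2\delta n}$ vertices, and there are at least $\frac12e^{2hn-\delta n}$ edges. By two applications of the Cauchy--Schwarz inequality, there are at least $\frac1{16}e^{4hn-12\delta n}$ quadruples $(a,a',b,b')$ for which $ab,a'b,ab',a'b'$ are all edges. At most $2e^{4hn-hm+8\delta n}$ quadruples have $a=a'$ on $[-m,0)$ or $b=b'$ on $[0,m)$. So we can choose a quadruple for which neither holds.

Let $-j\ge-m$ be the last time at which $a$ and $a'$ differ. Take good orbits with itineraries $ab,a'b,ab',a'b'$, and let $\bx,\bx',\by,\by'$ be their pasts starting at time $1-j$. Then $d(x_0,x_0')\le\eta:=\lambda^{1-n}$. Since $d(x_1,x_1')\ge cn^{-3}>\eta$, it follows from \eqref{eq:exp} that $d(x_1,x_1')>1$. The same holds for $(\by,\by')$. We obtain a rectangle of depth $n-m$. As $b$ and $b'$ differ before time $m$, its width satisfies
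\[
cn^{-3}\Lambda^{-2m}\le w\le w_0 .
\]
By Lemma~\ref{lem:upper}, both $|R(F)|$ and $|R(F+se_\alpha)|$ are at most $Cn^3s^2$. Hence $\|R\|_q\le Cn^3\lambda^{-n/4}$. For large $n$ this contradicts Lemma~\ref{lem:lower}.
\end{proof}

\subsection{Two counting lemmas}

The first lemma turns transversality into a complexity bound. Given a partition $\cP$ of $Y$ into sets of diameter at most $\Lambda^{-2k}$, the \emph{type} of a fork $(\bx,\bx')$ is the pair $(\cP(x_k),\cP(x_k'))$.

\begin{lem}\label{lem:cover}
Suppose that $TY=Y$ and that $Y$ has property $P(k,n)$, where $k,n\ge1$.
\begin{enumerate}
\item[(i)] $p_Y(n)\le3\kappa n\,p_Y(2k)^3$.
\item[(ii)] Let $0\le m\le n$. Suppose that the $\Lambda^{-m}$-forks in $Y$ have at most $\Pi$ types, and that $p_S(n)\le J$ for all $S\subset Y$ of diameter at most $\Lambda^{k-n}$. Then
\[
p_Y(n)\le2\kappa n\Pi+kJ\Pi+p_Y(m+1).
\]
\end{enumerate}
\end{lem}

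\begin{proof}
For (i), take $m=0$ and $\#\cP=p_Y(2k)$. Put $\eta_i=\lambda^{i/2}\Lambda^{-n}$, and let $i_*$ be the largest $i$ with $\eta_i\le\Lambda^{-m}$. Then $i_*\le2\kappa n$ and $\eta_{i_*}\ge\Lambda^{-m-1}$. Call $i\in[1,i_*]$ a \emph{fork time} of $z\in Y$ if there is an $\eta_i$-fork $(\bx,\bx')$ in $Y$ with $x_i=z$. Fix one such fork for each fork time.

For $z,\tilde z\in Y$ write $d_i=d(T^iz,T^i\tilde z)$. We make two observations.
\begin{enumerate}
\item[(a)] Suppose $d_i\le\eta_i$, where $1\le i\le i_*$. If $d_{i-1}\le1$, then $d_{i-1}\le\eta_{i-1}$. The condition $d_{i-1}\le1$ is automatic when $i$ is not a fork time of $z$.
\item[(b)] Suppose that $i$ is a fork time of both points, with the same type. Then $d_i\le\lambda^{k/2}\eta_i$ by $P(k,n)$. Pulling back gives $d_{i-k}\le\eta_{i-k}$ if $i\ge k$, and $d_0\le\Lambda^{k-n}$ if $i<k$.
\end{enumerate}

To prove (i), classify $z$ by $\cP(z)$, by its first fork time in $(k,i_*]$, and by the corresponding type. If there is no such time, use $\cP(z)$ and $\cP(T^{i_*}z)$. Two points of one class have $d_i\le1$ for $i\le k$. So (a) and (b) give $d_0\le\eta_0=\Lambda^{-n}$.

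To prove (ii), classify $z$ by its first fork time $i$ and the corresponding type. Classes with $i\ge k$ have diameter at most $\Lambda^{-n}$, and classes with $i<k$ have diameter at most $\Lambda^{k-n}$. By (a), the points with no fork time are covered by $p_Y(m+1)$ sets of diameter at most $\Lambda^{-n}$.
\end{proof}

The second lemma is a version of Gusfield's bound \cite{Gus80}, with the same doubling proof. See \cite{GR} for related bounds with several parameters.

\begin{lem}\label{lem:gus}
Consider a directed graph with $v$ vertices whose edge weights are affine functions on $\R^N$. Fix $\delta>0$ and put $l=\lceil\log_2v\rceil$. Call a vertex \emph{tight} if it lies on a closed walk of length in $[1,2^l]$ and weight at least $-\delta$. As the parameter ranges over $\R^N$, the set of tight vertices takes at most $\exp(C_N(\log2v)^2)$ values.
\end{lem}

\begin{proof}
Let $W_j(a,b)$ be the largest weight of a walk from $a$ to $b$ of length in $[1,2^j]$. Suppose that $\R^N$ has been partitioned into sets on which every $W_j(a,b)$ is affine or $-\infty$. On each such set,
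\[
W_{j+1}(a,b)=\max\Big\{W_j(a,b),\ \max_{a'}\big(W_j(a,a')+W_j(a',b)\big)\Big\}
\]
is a maximum of at most $v+1$ affine functions. All $W_{j+1}(a,b)$ therefore become affine or $-\infty$ after subdividing according to the signs of at most $H=v^2(v+1)^2$ affine functions. These have at most $(2H+1)^N$ sign patterns. We do this $l$ times, and subdivide once more by the signs of the functions $W_l(a,a)+\delta$.
\end{proof}

\subsection{Parameter exclusion}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
Let $\eps>0$ be small, depending only on $T$. Suppose that $\bt$ is regular and $X_\bt$ is infinite. By Proposition~\ref{prop:entropy}, $X_\bt$ lies in a compact set $U$ which contains no periodic point of period at most $\pi_0$ and satisfies $p_U(n_*)\le e^{\eps n_*/\kappa}$ for some $n_*$. We can take $U$ to be a finite union of closed balls from a fixed countable family. So it suffices to fix $U$ and $n_*$, and to consider the regular $\bt$ with $X_\bt\subset U$. By \eqref{eq:submult},
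\begin{equation}\label{eq:apriori}
p_Y(n)\le e^{\eps n}\qquad\text{if }TY\subset Y\subset U\text{ and }n_*\mid n .
\end{equation}

The map $\bt\mapsto X_\bt$ is Borel, since the maximizing measure depends continuously on regular $\bt$. The conclusions of the theorem are Borel conditions on $X_\bt$. Let $q$ be given by Lemma~\ref{lem:lower}. By Fubini's theorem we may fix all $t_\alpha$ with $|\alpha|>q$. Denote the remaining coordinates by $t\in[-1,1]^N$, and write $F_t$, $E_t$, $X_t$ accordingly. Let $\cA_0$ be the set of regular $t$ with $X_t\subset U$. For $I\subset\cA_0$ put $Y_I=\bigcup_{t\in I}X_t$, so that $TY_I=Y_I$.

Let $n_0$ be a large multiple of $n_*$, and put $n_j=2^jn_0$. Starting from $\cQ_0=\{\cA_0\}$, we construct decreasing sets $\cA_j$ with successively finer finite partitions $\cQ_j$. Put
\[
\phi_j=1+\max_{I\in\cQ_j}\log p_{Y_I}(n_j).
\]
Suppose that $\cA_{j-1}$ and $\cQ_{j-1}$ are given, and write $n=n_j$. The constants in Steps 1--3 do not depend on $j$ or $n_0$.

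\smallskip
\emph{Step 1: subdivision.} Let $I\in\cQ_{j-1}$. By \eqref{eq:submult} and \eqref{eq:apriori}, there is a $\Lambda^{-4n}$-dense set $V\subset Y_I$ of cardinality
\[
v\le\min\{e^{4\eps n},e^{8\kappa\phi_{j-1}}\}.
\]
For $a,b\in V$, draw an edge $a\to b$ if $d(Ta,b)\le2\Lambda^{1-4n}$. Give it the weight $F_t(a)-\beta(F_t)$, which is an affine function of $(t,\beta(F_t))\in\R^{N+1}$. Define tight vertices as in Lemma~\ref{lem:gus}, with $\delta=\Lambda^{-3n}$. Subdivide $I$ according to the set of tight vertices. There are at most $\exp(C\phi_{j-1}^2)$ pieces. We claim that
\begin{equation}\label{eq:tight}
E_t\le\Lambda^{-2n}\text{ on }X_{t'}\qquad\text{whenever $t,t'$ lie in the same piece.}
\end{equation}

By \eqref{eq:mane}, a closed walk $(a_i)$ of length at most $2v$ has weight
\begin{equation}\label{eq:weight}
-\sum_iE_t(a_i)+O(v\Lambda^{-4n})
\end{equation}
at the parameter $t$, and $v\Lambda^{-4n}=o(\Lambda^{-3n})$. Let $x\in X_{t'}$, and let $a\in V$ be within $\Lambda^{-4n}$ of $x$. Follow the orbit of $x$ until it returns within $\Lambda^{-4n}$ of $x$, replace its points by nearby points of $V$, and delete loops. This gives a closed walk through $a$ of length at most $v$, along which $E_{t'}\le C\Lambda^{-4n}$. By \eqref{eq:weight}, $a$ is tight for $t'$. It is therefore tight for $t$, and \eqref{eq:weight} gives $E_t(a)\le2\Lambda^{-3n}$. This proves \eqref{eq:tight}.

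\smallskip
\emph{Step 2: exclusion.} Choose a $\Lambda^{-4n}$-dense set $W\subset Y_{\cA_{j-1}}$ with
\begin{equation}\label{eq:W}
\#W\le\min\{e^{4\eps n},\ \#\cQ_{j-1}\,e^{8\kappa\phi_{j-1}}\}.
\end{equation}
Let $k=k_j$ be the least integer with $\lambda^{k/4}\ge n(\#W)^4$. Since $\eps$ is small and $n_0$ is large,
\begin{equation}\label{eq:k}
c\log n\le k\le2^{-41}n .
\end{equation}
For each $(a,b,a',b')\in W^4$ consider the functional
\[
\tilde R(g)=S_kg(a)-S_kg(b)-S_kg(a')+S_kg(b'),
\]
and exclude all $t$ with $|\tilde R(F_t)|<\lambda^{-k/4}\|\tilde R\|_q$. Each quadruple excludes a slab of measure at most $C\lambda^{-k/4}$, so the total excluded measure is at most $C/n$. Let $\cA_j$ be what remains of $\cA_{j-1}$, and let $\cQ_j$ be its partition by the pieces from Step~1.

\smallskip
\emph{Step 3: for $I\in\cQ_j$, the set $Y_I$ has property $P(k,n)$.} Suppose that two $\eta$-forks violate it. They form a rectangle of depth $k$ with
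\[
\lambda^{k/2}\eta<w\le\Lambda^{-k}\le w_0 .
\]
Approximating $x_k,y_k,x_k',y_k'$ by points of $W$, we obtain a functional $\tilde R$ with $|R(g)-\tilde R(g)|\le C\eta\Lip(g)$. Take $t\in I$. As $t$ was not excluded, Lemma~\ref{lem:lower} gives
\[
|R(F_t)|\ge c\lambda^{-k/4}w-C\eta\ge(c\lambda^{-k/4}-C\lambda^{-k/2})w .
\]
On the other hand, Lemma~\ref{lem:upper} and \eqref{eq:tight} give
\[
|R(F_t)|\le C(\eta+\lambda^{-k}w)+2k\Lambda^{-2n}\le C\lambda^{-k/2}w .
\]
These estimates are incompatible, since $k$ is large by \eqref{eq:k}.

\smallskip
\emph{Step 4: bootstrap.} Constants may now depend on $n_0$. Step~3 and Lemma~\ref{lem:cover}(i) give
\begin{equation}\label{eq:rec1}
\phi_j\le Cj+3\phi_i\qquad\text{whenever }i<j\text{ and }n_i\ge2k_j .
\end{equation}
Step~1 and \eqref{eq:W} give
\begin{equation}\label{eq:rec2}
k_j\le C\sum_{i<j}\phi_i^2 .
\end{equation}
By \eqref{eq:k} we may take $i=\max(j-40,0)$ in \eqref{eq:rec1}. Hence $\phi_j\le C3^{j/40}\le C2^{j/20}$, and so $k_j\le C2^{j/10}$ by \eqref{eq:rec2}. For large $j$ we may therefore take $i=\lfloor j/4\rfloor$ in \eqref{eq:rec1}. This yields $\phi_j\le Cj$, and then $k_j\le Cj^3$.

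Let $t\in\bigcap_j\cA_j$, and put $k(n)=k_j$ for $n_{j-1}<n\le n_j$. Then $X_t$ has property $P(k(n),n)$, and $c\log n\le k(n)\le C(\log n)^3$. The bound on $\phi_j$ gives $p_{X_t}(n)\le n^C$ for large $n$. Lemma~\ref{lem:cover}(i) improves this to $n(\log n)^C$. Finally, the total excluded measure is at most $C/n_0$, with $C$ independent of $n_0$. Letting $n_0\to\infty$ completes the proof.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

In \S\S\ref{ss:strategy}--\ref{ss:types} we fix a regular $\bt$ satisfying the conclusion of Theorem~\ref{thm:trans}. We assume that $X=X_\bt$ is infinite, and derive a contradiction. Let $\mu$ be the maximizing measure and put $p=p_X$. All forks are taken in $X$, and constants may depend on $\bt$. Locking is proved in \S\ref{ss:lock}.

\subsection{Strategy of the proof}\label{ss:strategy}

An \emph{$n$-component} is a class of the equivalence relation on $X$ generated by $d(x,y)\le\Lambda^{-n}$. There are at most $p(n)$ such classes. Each is open and closed in $X$, and has diameter at most $2p(n)\Lambda^{-n}$. The map $T$ sends each $(n+1)$-component into an $n$-component.

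An \emph{$n$-cycle} is a cyclic sequence $(z_i)$ in $X$ with $d(Tz_i,z_{i+1})\le\Lambda^{-n}$ for all $i$. Let $\ell(n)$ be the least length of an $n$-cycle. The function $\ell$ is non-decreasing, and $\ell(n)\le p(n)$ by the pigeonhole principle.

For large $k$, the $3k$-components have diameter at most $\Lambda^{-2k}$, and we use them as the partition $\cP$ that defines types. Let $\cT_k(m)$ be the set of types of $\Lambda^{-m}$-forks. This set decreases as $m$ increases.

The proof rests on two propositions, proved in \S\ref{ss:poly} and \S\ref{ss:types}.

\begin{prop}\label{prop:cob}
There is a constant $a>1$ such that the following holds with $\rho(n)=\lceil\exp((\log n)^a)\rceil$. For every large $n$ and every $n$-component $A$, there is a function $u:X\to\R$, constant on $\rho(n)$-components, such that
\begin{equation}\label{eq:cob}
1_A-\mu(A)=u\circ T-u .
\end{equation}
\end{prop}

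\begin{prop}\label{prop:types}
For large $n$ and $k=k(n)$, we have
\[
\#\cT_k(3k^2)\le(\log\log\log\log n)^C .
\]
\end{prop}

\subsection{Periodicity, assuming Propositions~\ref{prop:cob} and~\ref{prop:types}}

Let $L$ be large and put $k=k(L)$. Define
\[
m_0=\lceil(\log L)^9\rceil\ge3k^2,\qquad m_{i+1}=\rho(2m_i).
\]
Since $\log\log m_{i+1}\le2a\log\log m_i$, we have $m_i\le L$ for all $i\le c\log\log\log L$. By Proposition~\ref{prop:types}, the sets $\cT_k(m_i)$ cannot decrease strictly that many times. So there are $m\ge m_0$ and $m'=\rho(2m)\le L$ with
\begin{equation}\label{eq:stable}
\cT_k(m)=\cT_k(m').
\end{equation}

\begin{lem}\label{lem:improve}
Let $m\le n\le2m$, and let $A$ be an $n$-component. Then the function $u$ in \eqref{eq:cob} is constant on $(n+k)$-components.
\end{lem}

\begin{proof}
Suppose not. Choose $x_0,x_0'\in X$ with $u(x_0)\ne u(x_0')$ at the least possible distance $\eta$. Then $\Lambda^{-m'}<\eta\le\Lambda^{-n-k}$. Extend these points to pasts $\bx,\bx'$ in $X$.

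If $d(x_1,x_1')\le1$, then $d(x_1,x_1')<\eta$. Both $u$ and $1_A$ would then agree at $x_1$ and $x_1'$, and \eqref{eq:cob} would give $u(x_0)=u(x_0')$. Thus $(\bx,\bx')$ is an $\eta$-fork.

By \eqref{eq:stable}, there is a $\Lambda^{-m'}$-fork $(\by,\by')$ of the same type. It is also an $\eta$-fork, and $u(y_0)=u(y_0')$. By $P(k,L)$ we have $d(x_0,y_0)\le\lambda^{k/2}\eta$, and hence
\[
d(x_i,y_i)\le\lambda^{k/2-i}\eta\le\Lambda^{-n}\qquad(0\le i\le k).
\]
So $1_A(x_i)=1_A(y_i)$ for these $i$. Moreover $d(x_k,y_k)<\eta$, so $u(x_k)=u(y_k)$. Summing \eqref{eq:cob} along the two pasts gives $u(x_0)=u(y_0)$. By symmetry, $u(x_0')=u(y_0')$. Therefore $u(x_0)=u(x_0')$, a contradiction.
\end{proof}

Let $m\le n\le2m$. Sum \eqref{eq:cob} along an $(n+k)$-cycle. By Lemma~\ref{lem:improve} the right side cancels, so the cycle visits every $n$-component $A$ with frequency $\mu(A)>0$.

The map $T|_X$ is not injective. Otherwise, by compactness, there would be no $\eta$-fork for small $\eta$. Pulling back a fine cover of $X$ would then give arbitrarily fine covers of the same cardinality, and $X$ would be finite.

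So we can take $x\ne x'$ in $X$ with $Tx=Tx'$. As $d(x,x')>1$, their $n$-components are different. A shortest $(n+k)$-cycle visits both components, at points $z,z'$ with $d(Tz,Tz')\le4p(n)\Lambda^{1-n}$. Put $s=\lceil\sqrt m\,\rceil\ge k$. Exchanging the successors of $z$ and $z'$ splits the cycle into two $(n-s)$-cycles. Therefore
\[
\ell(n+s)\ge2\ell(n-s)\qquad(m\le n\le2m).
\]
It follows that $\ell(3m)\ge2^{\lfloor m/(2s)\rfloor}$. For large $L$, this contradicts $\ell(3m)\le p(3m)\le m^2$. Hence $X$ is finite, and being minimal, it is a periodic orbit.

\subsection{Cycles and polynomials}\label{ss:poly}

In this subsection we prove Proposition~\ref{prop:cob}. Let $\|Q\|$ denote the sum of the absolute values of the coefficients of a polynomial $Q$.

For large $n$, an $n$-cycle is $C\Lambda^{-n}$-shadowed by a periodic orbit, on which $E_F\le C\Lambda^{-n}$. Apply \eqref{eq:QG} to the measure on this orbit. We find that the empirical measure $\nu$ of the cycle satisfies
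\begin{equation}\label{eq:moments}
|\nu(Q)-\mu(Q)|\le r^{Cr}\|Q\|\,\Lambda^{-n/2}\qquad\text{if }\deg Q\le r\text{ and }r\ge2 .
\end{equation}

To use this we need a point without close early returns. The following is a weak form of a theorem of Mignosi, Restivo and Salemi \cite{MRS}.

\begin{lem}\label{lem:MRS}
There is $y\in X$ with $d(y,T^jy)\ge c\Lambda^{-2j}$ for all $j\ge1$.
\end{lem}

\begin{proof}
Take itineraries with respect to a partition of $X$ into open and closed sets of diameter at most $1$. Itineraries determine points, so none is periodic. Call $j$ \emph{bad} for $z$ if the itinerary of $z$ begins with three copies of a word of length $j$. It suffices to find a point for which no $j$ is bad.

Let $j$ be the least bad integer for some point $z$. Apply $T^j$ repeatedly until the itinerary begins with two copies of this word but not with three, and call the resulting point $z'$. Then $j$ is not bad for $z'$, and $z,z'$ share their first $2j$ symbols. Suppose that some $j'<j$ is bad for $z'$. If $3j'\le2j$, then $j'$ is bad for $z$. Otherwise the first $2j$ symbols have periods $j$ and $j'$. By the Fine--Wilf theorem they have period $\gcd(j,j')\le j/2$, which is then bad for $z$. Both cases contradict the choice of $j$.

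So no integer up to $j$ is bad for $z'$. Repeating this step and using compactness gives the required point.
\end{proof}

\begin{lem}\label{lem:girth}
For large $n$, we have $\ell(n)\ge cn/\log n$.
\end{lem}

\begin{proof}
Let $(z_i)$ be an $n$-cycle of length $l=\ell(n)$, and let $y$ be as in Lemma~\ref{lem:MRS}. Suppose that $z_i$ and $z_{i+j}$ are both within $\Lambda^{-s}$ of $y$, where $j\ge1$ and $1\le s\le n$. Then $d(y,T^jy)\le3\Lambda^{j-s}$, so $s\le C_1j$. Hence at most $C_1l/s$ terms of the cycle are within $\Lambda^{-s}$ of $y$.

We may assume that $C_1l<n$ and $l<n$. Then no term is within $\Lambda^{-n}$ of $y$. Summing over $s$, we see that the polynomial $Q(x)=\prod_i|x-z_i|^2$ satisfies $Q(y)\ge n^{-Cl}$.

Take a $\Lambda^{-n-2}$-dense subset of $X$ which contains $y$ and has at most $n^2$ points. Projecting a returning orbit segment of $y$ to this set and deleting loops, we obtain an $n$-cycle through $y$ of length at most $n^2$. The average of $Q$ on this cycle is at least $Q(y)/n^2$, while its average on $(z_i)$ is zero. Since $\deg Q=2l$ and $\|Q\|\le C^l$, \eqref{eq:moments} gives $n^{-Cl}\le n^{Cl}\Lambda^{-n/2}$. The lemma follows.
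\end{proof}

\begin{lem}\label{lem:local}
For large $n$, every $S\subset X$ of diameter at most $\Lambda^{-n}$ satisfies $p_S(2n)\le(\log n)^C$.
\end{lem}

\begin{proof}
Let $S'\subset S$ be a maximal set with mutual distances greater than $\Lambda^{-2n-1}$, so that $p_S(2n)\le\#S'$. Put $n'=\lfloor n/3\rfloor$ and $l=\min\{n',\ell(n')\}$. The points $T^iz$, with $z\in S'$ and $0\le i<l$, also have mutual distances greater than $\Lambda^{-2n-1}$. For equal times this follows from \eqref{eq:exp}. A failure at times $i<i'$ would give $d(T^iz,T^{i'}z)\le\Lambda^{-n'}$, and hence an $n'$-cycle of length less than $l$. Thus $l\cdot\#S'\le p(2n+1)$. Now apply Lemma~\ref{lem:girth} and Theorem~\ref{thm:trans}.
\end{proof}

\begin{lem}\label{lem:approx}
For large $n$ and every $n$-component $A$, there is a polynomial $Q$ such that $|Q-1_A|\le e^{-n/2}$ on $X$ and
\[
\max\{\deg Q,\ \log\|Q\|\}\le\exp((\log n)^C).
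\]
\end{lem}

\begin{proof}
Fix $z\in A$ and put $\psi_z(x)=c|x-z|^2$, with $c$ chosen so that $\psi_z\le1$ on $M$ for every $z$. Choose an integer $N\in[n,Cn]$, independent of $z$, such that $\psi_z>2^{-N}$ on $X\setminus A$. Let $i_1<\dots<i_J$ be the integers $i\in[0,N)$ for which $\psi_z(X)$ meets $(2^{-i-1},2^{-i}]$.

We have $J\le(\log n)^C$. Indeed, for large $s$, Lemma~\ref{lem:local} covers the set
\[
\{x\in X:\ \Lambda^{-3s/2}\le d(x,z)\le\Lambda^{-s-1}\}
\]
by $(\log s)^C$ subsets of diameter at most $\Lambda^{-2s}$. On each of them $\psi_z$ varies by a factor of at most $2$. Only $O(\log n)$ values of $s$, all at most $Cn$, are needed.

Put
\[
h_z=\prod_{l=1}^J\big(1-2^{i_l}\psi_z\big)^{2r_l},\qquad r_l=(4N)^{J+1-l}.
\]
Suppose $\psi_z(x)\in(2^{-i_l-1},2^{-i_l}]$. The factors before the $l$-th are at most $1$, and the $l$-th is at most $4^{-r_l}$. The product of the later factors is at most $4^{N(r_{l+1}+\dots+r_J)}\le2^{r_l}$. So $h_z(x)\le2^{-4N}$. If instead $\psi_z(x)\le2^{-N}$, then
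\[
1-2^{N+1}\psi_z(x)\sum_lr_l\le h_z(x)\le1 .
\]
Therefore $0\le h_z\le1$ on $X$, $h_z\le2^{-4N}$ on $X\setminus A$, and $h_z\ge1/2$ where $\psi_z\le2^{-2N}$.

The component $A$ is covered by at most $n^2$ of the sets $\{\psi_z\le2^{-2N}\}$ with $z\in A$. Let $H$ be the sum of the corresponding $h_z$, divided by $n^2$. Then $0\le H\le1$ on $X$, $H\ge1/(2n^2)$ on $A$, and $H\le2^{-4n}$ on $X\setminus A$. The polynomial $Q=1-(1-H)^{n^3}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cob}]
Put $r=\rho(n)$. Consider the directed graph whose vertices are the $r$-components, with an edge $A_1\to A_2$ when $TA_1$ meets $A_2$. It is strongly connected because $X$ is minimal.

Given a simple cycle in this graph, choose in each of its vertices a point that is mapped into the next vertex. We obtain an $\lfloor r/2\rfloor$-cycle of length at most $r^2$. Let $\nu$ be its empirical measure. If $a$ is large enough, then \eqref{eq:moments} and Lemma~\ref{lem:approx} give
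\[
|\nu(A)-\mu(A)|\le3e^{-n/2}<\tfrac12r^{-4}
\]
for all large $n$. The numbers $\nu(A)$ are rational with denominators at most $r^2$. So they have the same value $\omega$ for all simple cycles.

It follows that $1_A-\omega$ sums to zero along every closed walk. By strong connectedness, there is a function $u$ on the vertices with $u(A_2)-u(A_1)=1_A|_{A_1}-\omega$ for every edge $A_1\to A_2$. Thus $u\circ T-u=1_A-\omega$, and integration gives $\omega=\mu(A)$.
\end{proof}

\subsection{The number of types}\label{ss:types}

In this subsection we prove Proposition~\ref{prop:types}. Forks play the role of special words in a subshift, whose number is governed by the increments of the complexity function. Put
\[
B(x)=\max_{1\le m\le x}\frac{p(m)}{m}\ge1 .
\]

\begin{lem}\label{lem:types}
For large $k$, we have $\#\cT_k(3k^2)\le CB(3k^2)^2$.
\end{lem}

\begin{proof}
Write $B=B(3k^2)$. Let $\cC_j$ be the set of $j$-components and put $c_j=\#\cC_j$. The sequence $c_j$ is non-decreasing, and $c_{2k^2}\le2k^2B$. So there is an interval $[j-k,j+3k]\subset[k^2,2k^2]$ with
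\[
c_{j+3k}-c_{j-k}\le CkB .
\]
The components at these scales have diameter at most $\Lambda^{-k^2/2}$. The map $T^{2k}$ induces a surjection $\cC_{j+2k}\to\cC_j$. Let $b(A)$ be the number of preimages of $A\in\cC_j$. Then
\begin{equation}\label{eq:excess}
\sum_{A\in\cC_j}(b(A)-1)\le CkB .
\end{equation}

We first show that $b(A)\le CB$. For $0\le i<k$, let $A^i\in\cC_{j-k}$ be the component containing $T^iA$. These $k$ components are distinct. Otherwise there would be a $\lfloor k^2/2\rfloor$-cycle of length less than $k$, contrary to Lemma~\ref{lem:girth}. The surjection $\cC_{j+3k}\to\cC_{j-k}$ induced by $T^{3k}$ factors into surjections
\[
\cC_{j+3k}\xrightarrow{T^{k-i}}\cC_{j+2k}\xrightarrow{T^{2k}}\cC_j\xrightarrow{T^i}\cC_{j-k}.
\]
So each $A^i$ has at least $b(A)$ preimages under it. Hence $k(b(A)-1)\le c_{j+3k}-c_{j-k}\le CkB$.

Now choose a $\Lambda^{-3k^2}$-fork $(\bx,\bx')$ of each type in $\cT_k(3k^2)$. For $0\le i<k$, let $A_1,A_2\in\cC_{j+2k}$ contain $x_{2k-i}$ and $x'_{2k-i}$ respectively. They have the same image in $\cC_j$, because $d(T^ix_0,T^ix_0')\le\Lambda^{-j}$.

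The pair $(A_1,A_2)$ determines $i$, since $2k-i-1$ is the last time $l\le2k$ at which $T^lA_1$ and $T^lA_2$ are at distance greater than $1/2$. In particular $A_1\ne A_2$. The pair also determines the type, since $T^{k-i}A_1$ and $T^{k-i}A_2$ lie in the $3k$-components of $x_k$ and $x_k'$. Using \eqref{eq:excess}, we conclude that
\[
k\cdot\#\cT_k(3k^2)\le\sum_{A\in\cC_j}b(A)(b(A)-1)\le CkB^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:types}]
Apply Lemma~\ref{lem:cover}(ii) with $k=k(n)$ and $m=3k^2\le(\log n)^9$. By Lemma~\ref{lem:local} we may take $J=(\log n)^C$. By Lemma~\ref{lem:types} we may take $\Pi=CB((\log n)^9)^2$. Hence $p(n)\le CnB((\log n)^9)^2$ for all large $n$. As $B$ is non-decreasing, this gives
\[
B(n)\le CB((\log n)^9)^2 .
\]
Theorem~\ref{thm:trans} gives $B(n)\le(\log n)^C$. Applying the displayed inequality twice, we obtain $B(n)\le(\log\log\log n)^C$. One more application of Lemma~\ref{lem:types} completes the proof.
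\end{proof}

\subsection{Locking}\label{ss:lock}

\begin{proof}[Completion of the proof of the Main Theorem]
We have shown that for almost every $\bt$, the function $F=f+\varphi_\bt$ is maximized by the invariant measure $\mu_O$ on a periodic orbit $O$. There are countably many periodic orbits, so we may fix $O$. Put $Q(x)=\prod_{z\in O}|x-z|^2$.

Fix all $t_\alpha$ with $|\alpha|>\deg Q$. The remaining coordinates for which $\mu_O$ is maximizing form a convex set, whose boundary is Lebesgue null. So for almost every $\bt$ such that $\mu_O$ maximizes $F$, it also maximizes $F+\eps Q$ for some $\eps>0$. This means that
\[
\mu_O(F)-\nu(F)\ge\eps\,\nu(Q)\qquad\text{for every invariant }\nu .
\]

Let $\psi=d(\cdot,O)$. Near $O$ we have $\psi\circ T\ge\lambda\psi$. Hence $\lambda\psi-\psi\circ T\le CQ$ on $M$, and integration gives $\nu(\psi)\le C\nu(Q)$. For $g\in\Lip(M)$, there is a function $v$ with $\Lip(v)\le C\Lip(g)$ such that $g-\mu_O(g)-v\circ T+v$ vanishes on $O$. Therefore
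\[
|\nu(g)-\mu_O(g)|\le C\Lip(g)\,\nu(\psi)\le C\Lip(g)\,\nu(Q).
\]
Since $\nu(Q)>0$ for $\nu\ne\mu_O$, the measure $\mu_O$ is the unique maximizing measure of $F+g$ whenever $\Lip(g)$ is small.
\end{proof}

\section{Proof of Theorems~\ref{thm:analytic}, \ref{thm:Cr} and~\ref{thm:family}}\label{sec:cor}

\begin{proof}[Proof of Theorems~\ref{thm:analytic} and~\ref{thm:Cr}]
Embed $M$ in $\R^D$, analytically or smoothly as appropriate. With the distance of an adapted Riemannian metric, $T$ is expanding in our sense. Let $\mathcal H$ be $H^\infty(\Omega)$ or $C^r(M)$. The natural map $\mathcal H\to\Lip(M)$ is continuous, so the locked functions form an open subset of $\mathcal H$.

For each norm defining the topology of $\mathcal H$, the norm of $e_\alpha$ grows at most exponentially in $|\alpha|$. Hence $\bt\mapsto\varphi_\bt$ is a continuous map from the compact parameter cube into $\mathcal H$. The image of $\PP$ is thus a probability measure with compact support, and this support contains $0$. By the Main Theorem, it gives full mass to every translate of the set of locked functions. So this set is prevalent and dense.

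Finally, $C^\omega(M)$ is the union of the continuous images of the spaces $H^\infty(\Omega)$, and it embeds continuously in $\Lip(M)$. This gives density and openness in $C^\omega(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
The set of $(s,\bt)$ such that $f_s+\varphi_\bt$ is locked is open. By the Main Theorem, its section at each $s$ has full $\PP$-measure. The result follows from Fubini's theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHLS} F.~Bianchi, J.~Huang, Z.~Li and Y.~Sun, \emph{Lyapunov maximizing measures for hyperbolic rational maps}, arXiv:2612.28935.

\bibitem{Boc18} J.~Bochi, \emph{Ergodic optimization of Birkhoff averages and Lyapunov exponents}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem{BZ16} J.~Bochi and Y.~Zhang, \emph{Ergodic optimization of prevalent super-continuous functions}, Int. Math. Res. Not. (2016).

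\bibitem{Bou00} T.~Bousch, \emph{Le poisson n'a pas d'ar\^etes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{36} (2000).

\bibitem{Bou11} T.~Bousch, \emph{Le lemme de Ma\~n\'e--Conze--Guivarc'h pour les syst\`emes amphi-dynamiques rectifiables}, Ann. Fac. Sci. Toulouse Math. \textbf{20} (2011).

\bibitem{BQ07} X.~Bressaud and A.~Quas, \emph{Rate of approximation of minimizing measures}, Nonlinearity \textbf{20} (2007).

\bibitem{Con16} G.~Contreras, \emph{Ground states are generically a periodic orbit}, Invent. Math. \textbf{205} (2016).

\bibitem{DLZ24} J.~Ding, Z.~Li and Y.~Zhang, \emph{On the prevalence of the periodicity of maximizing measures}, Adv. Math. \textbf{438} (2024).

\bibitem{GR} K.~Gajjar and J.~Radhakrishnan, \emph{Parametric shortest paths in planar graphs}, arXiv:1811.05115.

\bibitem{GS} R.~Gao and W.~Shen, \emph{Low complexity of optimizing measures over an expanding circle map}, arXiv preprint, June 2022.

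\bibitem{GSZ} R.~Gao, W.~Shen and R.~Zhang, \emph{Typicality of periodic optimization over an expanding circle map}, arXiv:2501.10949.

\bibitem{Gus80} D.~Gusfield, \emph{Sensitivity analysis for combinatorial optimization}, Ph.D. thesis, University of California, Berkeley, 1980.

\bibitem{HKL26} Z.~Hao, I.~Koval and Z.~Li, \emph{Prevalence of the periodicity of maximizing measures}, arXiv:2611.34744.

\bibitem{HLMXZ} W.~Huang, Z.~Lian, X.~Ma, L.~Xu and Y.~Zhang, \emph{Ergodic optimization theory for a class of typical maps}, J. Eur. Math. Soc. (2025).

\bibitem{HO96} B.~R.~Hunt and E.~Ott, \emph{Optimal periodic orbits of chaotic systems}, Phys. Rev. Lett. \textbf{76} (1996).

\bibitem{HSY92} B.~R.~Hunt, T.~Sauer and J.~A.~Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992).

\bibitem{Jen19} O.~Jenkinson, \emph{Ergodic optimization in dynamical systems}, Ergodic Theory Dynam. Systems \textbf{39} (2019).

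\bibitem{MRS} F.~Mignosi, A.~Restivo and S.~Salemi, \emph{Periodicity and the golden ratio}, Theoret. Comput. Sci. \textbf{204} (1998).

\bibitem{Mor08} I.~D.~Morris, \emph{Maximizing measures of generic H\"older functions have zero entropy}, Nonlinearity \textbf{21} (2008).

\bibitem{Mor21} I.~D.~Morris, \emph{Prevalent uniqueness in ergodic optimisation}, Proc. Amer. Math. Soc. \textbf{149} (2021).

\bibitem{PU10} F.~Przytycki and M.~Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, Cambridge University Press, 2010.

\bibitem{Tsu01} M.~Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity \textbf{14} (2001).

\bibitem{YH99} G.~Yuan and B.~R.~Hunt, \emph{Optimal orbits of hyperbolic systems}, Nonlinearity \textbf{12} (1999).

\end{thebibliography}

\end{document}
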